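\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\mS}{\mathbb S}
\newcommand{\mP}{\mathbb P}
\newcommand{\mE}{\mathbb E}
\newcommand{\cE}{\mathcal E}
\newcommand{\cM}{\mathcal M}
\newcommand{\pa}{\partial}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\Ric}{Ric}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\title[Blow-up of the stochastic harmonic map flow]{Almost sure blow-up of the
stochastic harmonic map flow in dimensions three and higher}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

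\begin{abstract}
The stochastic harmonic map flow describes the relaxation of a manifold-valued
field under random fluctuations. We consider it on a closed manifold of
dimension $n\ge3$, with a noise that is white in time, smooth in space and
nondegenerate. We first remove the noise by a stochastic flow on the target, and
prove a monotonicity formula that holds at all points and scales at once. We then
show that, if $\pi_j(N)\ne0$ for the target $N$ and some $3\le j\le n$, every
smooth solution blows up before any prescribed time with positive probability.
For gradient noise and targets such as $\mS^k$, $3\le k\le n$, or $SU(\ell)$,
every smooth solution blows up almost surely, and its lifespan has an
exponential tail. No symmetry is assumed, the noise may be arbitrarily weak, and
the initial map may be constant.
\end{abstract}
\maketitle

\section{Introduction}

The harmonic map heat flow \cite{ES} is the gradient flow of the Dirichlet energy
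for maps between manifolds. Let $(M,g)$ be a closed connected Riemannian manifold
of dimension $n$, and let $N\subset\R^L$ be a closed connected submanifold of
dimension $k$. We write $P(y)$ for the orthogonal projection onto $T_yN$ and $A$
for the second fundamental form of $N$. The energy and the tension of a map
$v:M\to N$ are
\[
\cE(v)=\int_M|\nabla v|^2,\qquad
\tau(v)=P(v)\Delta v=\Delta v-A(v)(\nabla v,\nabla v),
\]
and the flow is $\pa_tu=\tau(u)$. For $N=\mS^2$ it is the
Landau--Lifshitz--Gilbert equation without precession. Smooth solutions may break
down in finite time \cite{CG,CDY}. In particular, Chen and Ding \cite{CD} proved
this for initial maps of small energy in a nontrivial homotopy class. Other
solutions, such as those starting near a constant, remain smooth forever.

Thermal fluctuations are modelled by a random force tangent to $N$. This leads to
the equation
\begin{equation}\label{eq:main}
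du=\tau(u)\,dt+X(u)\circ dW,\qquad u(0)=v,
\end{equation}
where $W$ is a Wiener process with values in the maps $M\to\R^\nu$, the symbol
$\circ$ indicates Stratonovich integration, and $X(y):\R^\nu\to T_yN$ is a
\emph{surjective} linear map depending smoothly on $y\in N$. The two standard
choices are the gradient noise $X=P$ and, on $\mS^2$, the magnetic noise
$X(y)e=y\times e$. A basic question is whether such a noise prevents
singularities or creates them.

In \cite{BGJ,GLT}, weak martingale solutions are constructed for the stochastic
Landau--Lifshitz--Gilbert equation in three dimensions. In \cite{LMR},
probabilistically strong energy-variational solutions of \eqref{eq:main} are
constructed for $N=\mS^2$, together with a weak--strong uniqueness principle.
These results do not decide whether a smooth solution stays smooth. On the
two-dimensional torus, Hocquet \cite{H1} obtained solutions that are regular
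except at finitely many times.

The closest result to ours is in \cite{H2}. There Hocquet proves blow-up with
positive probability for corotational maps from the disc to $\mS^2$. He keeps
only a radial noise acting in one direction, so that the equation reduces to a
scalar one with a comparison principle. Glogi\'c, Hofmanov\'a and Luongo
\cite{GHL} prove blow-up with positive probability for supercritical wave maps
with additive noise, again in the corotational class. A nondegenerate noise
destroys this symmetry immediately. To our knowledge, it has been open whether
\eqref{eq:main} develops singularities under such a noise, and whether it can do
so with probability one.

In this paper we answer both questions for $n\ge3$. Under a condition on the
homotopy groups of $N$, which holds for $\mS^2$, blow-up has positive probability
from every initial map. For gradient noise and a class of targets containing
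$\mS^k$, $3\le k\le n$, it has probability one. The noise can create a thin tube
whose cross-section is homotopically nontrivial and whose scaled energy is small,
and such a tube cannot disappear smoothly. The probability of this event is
bounded below in terms of the energy alone. For the targets just mentioned, the
It\^o correction keeps returning the energy to a bounded set.

Several ingredients come from earlier work. The plan of steering a solution into
a set of data that blow up is used in \cite{dBD,H2}, and Romito \cite{R} obtained
almost sure blow-up for a dyadic model. Our deterministic mechanism is a local
form of that of \cite{CD}, and rests on Struwe's monotonicity formula
\cite{St,CS}. We remove the noise by the transformation of Doss and Sussmann
\cite{Do,Su}, which Goldys, Le and Tran \cite{GLT} carried out for rotations of
$\mS^2$. The quadratic form that governs our It\^o correction is the one used by
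Howard and Wei \cite{HW} and Ohnita \cite{O} to exclude stable harmonic maps. Its
connection with gradient Brownian flows is also known; see \cite{ER}.

Section~\ref{sec:def} contains the hypotheses and the notion of solution.
Section~\ref{sec:tech} collects the energy identities. In Section~\ref{sec:equiv}
we transform \eqref{eq:main} into a parabolic system with random coefficients.
Monotonicity and small-energy regularity are proved in Section~\ref{sec:mono},
and the main theorems in Section~\ref{sec:main}. Examples follow in
Section~\ref{sec:ex}, and three auxiliary lemmas are left to the Appendix.

The letters $C$ and $c$ stand for positive constants that depend on $M$, $N$, $X$
and the noise, and may change from line to line. Integrals without a domain are
over $M$.

\section{Definition of a smooth solution and the main result}\label{sec:def}

From now on $n\ge3$. Let $\beta_1,\beta_2,\dots$ be independent standard Brownian
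motions in $\R^\nu$ for a filtration $(\mathcal F_t)$ satisfying the usual
conditions. We take
\[
W(t,x)=\sum_{i\ge1}\varphi_i(x)\beta_i(t),\qquad q=\sum_{i\ge1}\varphi_i^2,
\]
with $\varphi_i\in C^\infty(M)$, and we make the following assumptions.
\begin{enumerate}
\item[(W1)] $\sum_i\|\varphi_i\|_{C^l}^2<\infty$ for every $l$.
\item[(W2)] The span of the $\varphi_i$ is dense in $C^1(M)$.
\item[(T)] $\pi_j(N)\ne0$ for some $j$ with $3\le j\le n$.
\end{enumerate}
For instance, the $\varphi_i$ may be the eigenfunctions of $\Delta$ multiplied by
nonzero, rapidly decreasing coefficients. Both (W1) and (W2) survive the
multiplication of $W$ by an arbitrarily small positive number.

\begin{definition}\label{def:sol}
Let $v\in C^\infty(M;N)$. A maximal smooth solution of \eqref{eq:main} consists
of a stopping time $\zeta>0$ and an adapted process $(u(t))_{t<\zeta}$ such that,
almost surely,
\begin{enumerate}
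\item $u\in C([0,\zeta);C^l(M;N))$ for every $l$;
\item for each $x\in M$, the process $u(\cdot,x)$ satisfies \eqref{eq:main} on
$[0,\zeta)$;
\item if $\zeta<\infty$, then $\limsup_{t\uparrow\zeta}\|\nabla u(t)\|_\infty=\infty$.
\end{enumerate}
\end{definition}

There is exactly one such solution (Lemma~\ref{lem:local}). We write $\mP_v$ and
$\mE_v$ to indicate its initial map. Local martingales on $[0,\zeta)$ are
localised by the times $R\wedge\inf\{t:\|u(t)\|_{C^2}\ge R\}$, $R\to\infty$.

For $z\in T_yN$ and an orthonormal basis $(e_\alpha)$ of $T_yN$, put
\begin{equation}\label{eq:Q}
Q(z)=\sum_{\alpha=1}^k\Big(2|A(z,e_\alpha)|^2-A(z,z)\cdot A(e_\alpha,e_\alpha)\Big).
\end{equation}
The submanifold $N$ is called \emph{superstrongly unstable} if $Q(z)<0$ for all
$z\ne0$.

Our main result has two parts. First, $\mP_v(\zeta\le T)>0$ for all $v$ and all
$T>0$, uniformly on sets of bounded energy. Second, if $X=P$ and $N$ is
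superstrongly unstable, then $\mP_v(\zeta<\infty)=1$ for all $v$. The full
statements are Theorems~\ref{thm:pos} and~\ref{thm:as}.

\section{Technical results}\label{sec:tech}

Let $X_1,\dots,X_\nu$ be the columns of $X$, and let $H=\sum_aD_{X_a}X_a$, where
$D$ is the derivative in $\R^L$. The It\^o form of \eqref{eq:main} is
\begin{equation}\label{eq:ito}
du=\big(\tau(u)+\tfrac12qH(u)\big)dt+\sum_{i,a}\varphi_iX_a(u)\,d\beta_i^a.
\end{equation}

\begin{lemma}\label{lem:ito}
Let $\omega(t,x)>0$ be smooth and deterministic, and let
$Z=\tau(u)+\nabla_{\nabla\log\omega}u$. Then, for $t<\zeta$,
\[
d\int\omega|\nabla u|^2
=\Big(\int\pa_t\omega|\nabla u|^2-2\int\omega\,\tau(u)\cdot Z+\int\omega J\Big)dt+d\cM,
\]
where $|J|\le C(1+|\nabla u|^2)$ and $\cM$ is a continuous local martingale with
\[
d\langle\cM\rangle\le C\Big(\int\omega\Big)\Big(\int\omega|Z|^2\Big)dt .
\]
If $X=P$, then in any orthonormal frame of $M$,
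\begin{equation}\label{eq:J}
J=k\sum_i|\nabla\varphi_i|^2+q\sum_{l=1}^nQ(\pa_lu).
\end{equation}
\end{lemma}

\begin{proof}
We apply It\^o's formula to \eqref{eq:ito} in $H^1(M;\R^L)$. The second-order
terms give
\[
J=\nabla u\cdot\nabla\big(qH(u)\big)+\sum_{i,a}\big|\nabla\big(\varphi_iX_a(u)\big)\big|^2,
\]
which has the stated bound by (W1). For a field $V$ tangent to $N$ along $u$,
integration by parts gives
$\int\omega\nabla u\cdot\nabla V=-\int\omega Z\cdot V$. Taking $V=\tau(u)$ yields
the drift. Taking $V=\varphi_iX_a(u)$ yields
\[
d\cM=-2\sum_{i,a}\Big(\int\omega\varphi_iX_a(u)\cdot Z\Big)d\beta_i^a ,
\]
and the Cauchy--Schwarz inequality bounds the bracket.

Now let $X=P$ and $z\in T_yN$. The symmetric matrix $D_zP$ exchanges the tangent
and normal spaces, and $(D_zP)e_\alpha=A(z,e_\alpha)$. Hence
$H=\sum_\alpha A(e_\alpha,e_\alpha)$ is normal, so that $z\cdot H=0$ and
$z\cdot D_zH=-A(z,z)\cdot H$. Moreover,
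\[
\sum_a|X_a|^2=k,\qquad\sum_aX_a\cdot D_zX_a=0,\qquad
\sum_a|D_zX_a|^2=2\sum_\alpha|A(z,e_\alpha)|^2 .
\]
Substituting these identities with $z=\pa_lu$ proves \eqref{eq:J}.
\end{proof}

The choice $\omega=1$ gives
\begin{equation}\label{eq:energy}
d\cE(u)\le\Big(\int J\Big)dt+d\cM\le C(1+\cE(u))\,dt+d\cM .
\end{equation}

Next we introduce Gaussian weights. Let $d(\cdot,\cdot)$ be the distance on $M$.
Fix a smooth symmetric function $\Gamma$ on $M\times M$ that equals $d^2$ near
the diagonal and satisfies $cd^2\le\Gamma\le d^2$. In either variable,
\begin{equation}\label{eq:Gamma}
|\nabla^2\Gamma-2g|\le C\Gamma,\qquad\big||\nabla\Gamma|^2-4\Gamma\big|\le C\Gamma^2 .
\end{equation}
For $x\in M$ and $0<\sigma\le1$, set
\[
G_{x,\sigma}=\sigma^{1-n/2}e^{-\Gamma(x,\cdot)/4\sigma},\qquad
\Theta_{x,\sigma}(v)=\int G_{x,\sigma}|\nabla v|^2 .
\]
Directly from the definition,
\begin{gather}
\int G_{x,\sigma}\le C\sigma,\qquad
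s^{2-n}\int_{B(x,s)}|\nabla v|^2\le2\,\Theta_{x,s^2}(v),\label{eq:G1}\\
\|G_{x,\sigma}-G_{x',\sigma'}\|_\infty
\le C(\sigma\wedge\sigma')^{-n/2}\big(d(x,x')+|\sigma-\sigma'|\big).\label{eq:G2}
\end{gather}
The following lemma is Struwe's computation \cite{St} with the noise included.

\begin{lemma}\label{lem:struwe}
Fix $x\in M$ and $t_0\in(0,1]$. For $t<t_0\wedge\zeta$, put $\sigma=t_0-t$ and
$\Psi(t)=\Theta_{x,\sigma}(u(t))$. There are a process $\mathcal D\ge0$ and a
continuous local martingale $\cM$ such that
\[
d\Psi\le\big(-2\mathcal D+C\sigma^{-1/2}\Psi+C(1+\cE(u))\big)dt+d\cM,\qquad
d\langle\cM\rangle\le C_1\sigma\mathcal D\,dt .
\]
The constants do not depend on $x$, $t_0$ or $v$.
\end{lemma}

\begin{proof}
We use Lemma~\ref{lem:ito} with $\omega=G_{x,\sigma}$. Put
$\psi=\Gamma(x,\cdot)/4\sigma$, so that $Z=\tau(u)-\nabla_{\nabla\psi}u$, and put
$\mathcal D=\int\omega|Z|^2$. The bound on the bracket follows from
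\eqref{eq:G1}.

For any vector field $Y$ on $M$, integration by parts gives
\[
\int\tau(u)\cdot\nabla_Yu
=\int\Big(\tfrac12|\nabla u|^2\operatorname{div}Y-\nabla_lY^m\,\pa_lu\cdot\pa_mu\Big).
\]
With $Y=\omega\nabla\psi=-\nabla\omega$, this becomes
\[
\int\omega Z\cdot\nabla_{\nabla\psi}u
=-\frac12\int\Delta\omega\,|\nabla u|^2-\int\omega\nabla^2\psi(\nabla u,\nabla u).
\]
Therefore the drift of $\Psi$ equals
\begin{equation}\label{eq:drift}
-2\mathcal D+\int(\pa_t\omega+\Delta\omega)|\nabla u|^2
+2\int\omega\nabla^2\psi(\nabla u,\nabla u)+\int\omega J .
\end{equation}
We have
\[
\frac{\pa_t\omega+\Delta\omega}{\omega}
=-\frac1\sigma+\frac{2n-\Delta\Gamma}{4\sigma}+\frac{|\nabla\Gamma|^2-4\Gamma}{16\sigma^2},
\qquad
2\nabla^2\psi=\frac g\sigma+\frac{\nabla^2\Gamma-2g}{2\sigma}.
\]
By \eqref{eq:Gamma}, the sum of the two middle terms of \eqref{eq:drift} is at
most $C\int\omega(\psi+\psi^2)|\nabla u|^2$. Where $\psi\le\sigma^{-1/4}$ we have
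$\psi+\psi^2\le2\sigma^{-1/2}$. Elsewhere,
\[
\omega(\psi+\psi^2)\le C\sigma^{1-n/2}\exp(-\sigma^{-1/4}/2)\le C .
\]
Finally, $\int\omega J\le C(1+\Psi)$.
\end{proof}

\section{Equivalence with a random parabolic system}\label{sec:equiv}

Consider the equation without its drift, with $x$ as a parameter:
\[
d\Phi_t(x,y)=X(\Phi_t(x,y))\circ dW(t,x),\qquad\Phi_0(x,y)=y .
\]
This is a stochastic differential equation on the compact manifold $M\times N$
with smooth coefficients. By (W1) and \cite[Sections 4.6 and 4.8]{K}, it has a
version for which every $\Phi_t(x,\cdot)$ is a diffeomorphism of $N$, with
inverse $\Phi_t^{-1}(x,\cdot)$. Both $\Phi_t$ and $\Phi_t^{-1}$ are continuous in
$t$ with values in $C^l(M\times N;N)$, for every $l$. We define a new unknown $m$
by
\begin{equation}\label{eq:DS}
u(t,x)=\Phi_t\big(x,m(t,x)\big).
\end{equation}

\begin{lemma}\label{lem:local}
For every $v\in C^\infty(M;N)$ there is a unique maximal smooth solution
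$(u,\zeta)$, and these solutions have the Markov property. The process $m$ is
continuously differentiable in $t$, satisfies $m(0)=v$, and obeys
\begin{equation}\label{eq:mineq}
|\pa_tm-\Delta m|\le C_0(1+|\nabla m|^2),\qquad|\nabla m|\le C_0(1+|\nabla u|).
\end{equation}
Here $C_0$ depends only on $M$, $N$ and a bound for the $C^2$ norms of $\Phi_t$
and $\Phi_t^{-1}$.
\end{lemma}

\begin{proof}
We apply the It\^o--Wentzell formula \cite[Section 3.3]{K} to $\Phi$ and to
$\Phi^{-1}$. It shows that $u$ solves \eqref{eq:main} if and only if
$D_y\Phi_t\,\pa_tm=\tau(u)$. By the composition formula for the tension, this is
the equation
\begin{equation}\label{eq:m}
\pa_tm=\tau(m)+b_t(x,m,\nabla m),\qquad
b_t=(D_y\Phi_t)^{-1}\tr\nabla D\Phi_t(D\hat m,D\hat m),
\end{equation}
where $\hat m(x)=(x,m(x))$. The term $b_t$ is tangent to $N$ at $m$. It is a
polynomial of degree two in $\nabla m$, and its coefficients and all their
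derivatives in $(x,m)$ are continuous in $t$. This gives the first bound in
\eqref{eq:mineq}, and the second follows by differentiating
$m=\Phi_t^{-1}(x,u)$.

Equation \eqref{eq:m} is solved path by path in the usual way. Let $\Pi$ be the
nearest point projection onto $N$. The semilinear system
\[
\pa_tm=\Delta m-D^2\Pi(m)(\nabla m,\nabla m)+b_t\big(x,\Pi(m),\nabla\Pi(m)\big)
\]
has a unique local solution, given by Picard iteration in $C^1$. The solution is
smooth in $x$ and continues as long as it stays near $N$ and its gradient stays
bounded; see \cite[Chapter 15]{T}. Since $b_t$ is tangent,
$(\pa_t-\Delta)|m-\Pi(m)|^2\le0$, and so $m$ stays in $N$.

The iteration shows that the solution up to time $t$ is a measurable function of
$v$ and $(\Phi_s)_{s\le t}$. Hence $u$ is adapted and $\zeta$ is a stopping time.
The Markov property follows from uniqueness and the independence of the
increments of $W$.
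\end{proof}

\section{Monotonicity and small-energy regularity}\label{sec:mono}

The martingale in Lemma~\ref{lem:struwe} depends on the centre $(x,t_0)$, and the
centre of a singularity is random. We therefore need a single event on which
monotonicity holds for all centres.

\begin{proposition}\label{pro:mono}
For all $K,\eps>0$ there is $r_0>0$ with the following property. If $\cE(v)\le K$,
then with probability at least $3/4$,
\[
\Theta_{x,\sigma}(u(t))\le2\,\Theta_{x,\sigma+t}(v)+\eps
\]
for all $x\in M$, $t\in[0,\zeta)$ and $\sigma>0$ such that $\sigma+t\le r_0^2$.
\end{proposition}

\begin{proof}
By \eqref{eq:energy} and Lemma~\ref{lem:mart}, there is $K_1=K_1(K)\ge1$ such
that, with probability at least $7/8$,
\begin{equation}\label{eq:K1}
\cE(u(t))\le K_1\qquad\text{for all }t<\zeta\wedge1 .
\end{equation}

For $l\ge1$ put $h_l=2^{-(n+1)l}$, and fix an $h_l$-net of $M$ with at most
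$Ch_l^{-n}$ points. Let $\mathcal G_l$ be the set of triples $(x',s,t')$ with
$x'$ in this net and
\[
s\in4^{-l}\Z,\qquad t'\in h_l\Z,\qquad0\le s<t'\le1,\qquad t'-s\le3\cdot4^{-l}.
\]
It has at most $C2^{Cl}$ elements. For such a triple, let $\Psi'$, $\mathcal D'$
and $\cM'$ be the processes of Lemma~\ref{lem:struwe} with centre $(x',t')$.
After time $s$ we have $d\langle\cM'\rangle\le3C_14^{-l}\mathcal D'dt$. We apply
Lemma~\ref{lem:mart}(1) with $\lambda=4^{l+1}/(3C_1)$. Outside an event of
probability $\exp(-c2^l)$, it gives
\begin{equation}\label{eq:grid}
\cM'_t-\cM'_s\le2\int_s^t\mathcal D'+2^{-l}\qquad\text{for all }t\in[s,t'\wedge\zeta).
\end{equation}
Choose $l_0$ so large that $\sum_{l\ge l_0}|\mathcal G_l|\exp(-c2^l)\le1/8$, and
put $r_0=2^{-l_0}$. With probability at least $3/4$, \eqref{eq:K1} holds and
\eqref{eq:grid} holds for all triples in $\bigcup_{l\ge l_0}\mathcal G_l$. We
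work on this event.

Let $x\in M$ and $t_0\in(0,r_0^2]$ be arbitrary, and let
$\Psi(t)=\Theta_{x,t_0-t}(u(t))$. The times
\[
s_l=4^{-l}\max\{0,\lfloor4^lt_0\rfloor-1\},\qquad l\ge l_0,
\]
increase from $s_{l_0}=0$ to $t_0$, and $t_0-s_l<2\cdot4^{-l}$. Consider a
nondegenerate interval $[s_l,s_{l+1}]$, and choose $(x',s_l,t')\in\mathcal G_l$
with $d(x,x')\le h_l$ and $0\le t'-t_0\le h_l$. On this interval both $t_0-t$ and
$t'-t$ lie in $[4^{-l-1},3\cdot4^{-l}]$. For $t<\zeta$ in the interval,
\eqref{eq:G2} and \eqref{eq:K1} give $|\Psi(t)-\Psi'(t)|\le CK_12^{-l}$, while
Lemma~\ref{lem:struwe} and \eqref{eq:grid} give
\[
\Psi'(t)\le\Psi'(s_l)+CK_12^{-l}+C2^l\int_{s_l}^t\Psi' .
\]
Gronwall's inequality then yields
\[
\Psi(t)\le e^{C2^{-l}}\big(\Psi(s_l)+CK_12^{-l}\big).
\]
Iterating in $l$, we obtain $\Psi(t)\le e^{Cr_0}(\Psi(0)+CK_1r_0)$ for all
$t<t_0\wedge\zeta$. It remains to increase $l_0$ if necessary and to take
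$t_0=\sigma+t$.
\end{proof}

For small $s>0$ and $x\in M$, fix a smooth probability density $\chi_{x,s}$
supported in $B(x,s)$, with $\chi_{x,s}+s|\nabla\chi_{x,s}|\le Cs^{-n}$. We write
$[v]_{x,s}=\int\chi_{x,s}v$. The next proposition says that, wherever the initial
map has small scaled energy, the solution is close to a local average of it.

\begin{proposition}\label{pro:reg}
For every $\eta\in(0,1)$ there is $\eps>0$, and for every $K$ there is then
$r_1>0$, such that the following holds. If $\cE(v)\le K$, then with probability
at least $1/2$ we have
\[
|u(t,x)-[v]_{x,\sqrt t}|\le\eta
\]
at every point $(t,x)$ with $0<t<\zeta$ and $t\le r_1^2$ for which
\begin{equation}\label{eq:small}
\Theta_{y,\sigma}(v)\le\eps\qquad\text{for all }y\in\overline B(x,2\sqrt t),\quad
\sigma\in[t/2,2t].
\end{equation}
\end{proposition}

\begin{proof}
The flow $\Phi_t$ does not depend on $v$ and is continuous at $t=0$. Hence, if
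$r_1$ is small, there is an event of probability at least $3/4$ on which, for all
$t\le r_1^2$ with $t<\zeta$, we have $|u-m|\le\eta/4$ and \eqref{eq:mineq} holds
with $C_0=C_0(M,N)$. We intersect it with the event of
Proposition~\ref{pro:mono}, and require $2r_1^2\le r_0^2$ and $r_1\le\eps$.

Let $(t,x)$ satisfy \eqref{eq:small}. By \eqref{eq:G1}, \eqref{eq:mineq} and
Proposition~\ref{pro:mono},
\begin{equation}\label{eq:morrey}
s^{2-n}\int_{B(y,s)}|\nabla m(t')|^2\le C\big(s^2+\Theta_{y,s^2}(u(t'))\big)\le C\eps
\end{equation}
whenever $y\in\overline B(x,2\sqrt t)$, $0\le t'\le t$ and $t'+s^2\in[t/2,2t]$.

First we use \eqref{eq:morrey} with $t'\in[t/2,t]$ and $s\le R:=\sqrt{t/2}$. If
$\eps$ is small in terms of $\eta$, Lemma~\ref{lem:pick} gives
$R|\nabla m(t)|\le\eta/8$ on $B(x,\sqrt t)$. Therefore
\[
|m(t,x)-[m(t)]_{x,\sqrt t}|\le\eta/4 .
\]
Next we use \eqref{eq:morrey} with $y=x$, $s=\sqrt t$ and $t'\in[0,t]$. Testing
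the equation for $m$ with $\chi=\chi_{x,\sqrt t}$, we find
\[
\Big|\frac{d}{dt'}[m(t')]_{x,\sqrt t}\Big|
\le\int|\nabla\chi||\nabla m|+C_0\int\chi\,(1+|\nabla m|^2)\le\frac{C\sqrt\eps}{t}.
\]
Thus $|[m(t)]_{x,\sqrt t}-[v]_{x,\sqrt t}|\le C\sqrt\eps\le\eta/4$ if $\eps$ is
small. Adding this to the previous estimate and to $|u-m|\le\eta/4$ proves the
claim. The conditions on $\eps$ do not involve $K$.
\end{proof}

\section{The main result}\label{sec:main}

We first describe a map whose neighbours blow up, and then show that the noise
can bring the solution close to it.

By (T), there is a smooth map $f:\R^j\to N$ that equals a point $p_*$ outside the
unit ball and represents a nonzero element of $\pi_j(N,p_*)$. Constants may now
depend on $f$. Write $\xi=(\xi',\xi'')\in\R^{j-1}\times\R^{n-j+1}$. For
$\rho\in(0,1/8)$ and $a\in[-1,1]$, let
\[
F_a(\xi)=f\Big(\frac{\xi'}\rho,\frac{|\xi''|^2-a}\rho\Big).
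\]
Then $F_{-1}\equiv p_*$, and every $F_a$ equals $p_*$ for $|\xi|\ge2$. The map
$F_1$ equals $p_*$ outside the tube
\[
\mathcal T=\big\{|\xi'|\le\rho,\ \big||\xi''|-1\big|\le\rho\big\}.
\]
Consider the $j$-dimensional disc
\[
\mathbb D=\{(\xi',\xi_j,0,\dots,0):|\xi'|^2+(\xi_j-1)^2\le1/4\}.
\]
Its boundary is at distance at least $1/4$ from $\mathcal T$. The map
$\xi\mapsto(\xi',\xi_j^2-1)/\rho$ embeds $\mathbb D$ in $\R^j$, and its image
contains the unit ball. Hence $F_1:(\mathbb D,\pa\mathbb D)\to(N,p_*)$ represents
$\pm[f]\ne0$.

For each $x_0\in M$ fix an isometry $T_{x_0}M\cong\R^n$, and put
$\iota(\xi)=\exp_{x_0}(r\xi)$ for $|\xi|\le3$. We always take $r\le1$ so small,
in terms of $M$, that $\iota$ multiplies distances by factors between $r/2$ and
$2r$. Define $U=U_{x_0,r}$ to be $F_1\circ\iota^{-1}$, extended to $M$ by $p_*$.
With constants independent of $\rho$ and $r$,
\begin{equation}\label{eq:U}
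|\iota(\mathcal T)|\le C\rho^jr^n,\qquad|\nabla U|\le\frac C{\rho r},\qquad
\cE(U)\le C\rho^{j-2}r^{n-2},
\end{equation}
and $\iota(\pa\mathbb D)$ is at distance at least $r/8$ from $\iota(\mathcal T)$.
We measure closeness to $U$ in the norm
\[
\|w\|_{x_0,r}^2=\int\omega_{x_0,r}\big(|w|^2+r^2|\nabla w|^2\big),\qquad
\omega_{x_0,r}=r^{-n}\Big(1+\frac{\Gamma(x_0,\cdot)}{r^2}\Big)^{-n}.
\]
Note that $\int\omega_{x_0,r}\le C$ and
$|\nabla\omega_{x_0,r}|\le Cr^{-1}\omega_{x_0,r}$.

\begin{lemma}\label{lem:collapse}
There is $\rho\in(0,1/8)$ such that for every $K$ there is $r_2>0$ with the
following property. If $r\le r_2$, $x_0\in M$ and
\[
\cE(v)\le K,\qquad\|v-U_{x_0,r}\|_{x_0,r}^2\le Kr^2,
\]
then $\mP_v(\zeta\le r^2)\ge1/2$.
\end{lemma}

\begin{proof}
Choose $\eta\in(0,1)$ so that $\Pi$ is defined and continuous on the closed
$2\eta$-neighbourhood of $N$. Let $\eps$ be given by Proposition~\ref{pro:reg}.
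For $\theta\in(0,1)$, to be chosen, consider the cylinder
\[
\mathcal C=[\theta^2r^2,r^2]\times\iota(\mathbb D),
\]
which is a topological ball of dimension $j+1$. Define a continuous map
$\overline U:\pa\mathcal C\to N$ to be $U$ on the bottom, and $p_*$ on the side
and the top. It represents $\pm[f]$, so it is not null-homotopic.

We claim that $\rho$ and $\theta$ can be fixed, independently of $r$ and $K$, so
that for all $(t,x)\in\pa\mathcal C$,
\begin{equation}\label{eq:claim}
\Theta_{y,\sigma}(U)\le\eps/4,\qquad|[U]_{x,\sqrt t}-\overline U(t,x)|\le\eta/2 .
\end{equation}
Here $y$ and $\sigma$ range as in \eqref{eq:small}.

On the top, and on the part of the side where $\sqrt t\ge r/32$, the estimates
\eqref{eq:U} give
\[
\Theta_{y,\sigma}(U)\le\sigma^{1-n/2}\cE(U)\le C\rho^{j-2},\qquad
|[U]_{x,\sqrt t}-p_*|\le C\rho^j .
\]
On the rest of the side, $y$ is at distance at least $r/16$ from
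$\iota(\mathcal T)$. Hence $[U]_{x,\sqrt t}=p_*$ and
\[
\Theta_{y,\sigma}(U)\le\sigma^{1-n/2}e^{-cr^2/\sigma}\cE(U)\le Cr^{2-n}\cE(U)\le C\rho^{j-2}.
\]
These constants do not depend on $\theta$. Since $j\ge3$, we can fix $\rho$ so
that \eqref{eq:claim} holds on the side and the top. On the bottom, \eqref{eq:G1}
and \eqref{eq:U} give
\[
\Theta_{y,\sigma}(U)\le C\theta^2/\rho^2,\qquad|[U]_{x,\sqrt t}-U(x)|\le C\theta/\rho .
\]
Fixing $\theta$ small proves the claim.

All the points $x$ and $y$ above lie in $B(x_0,5r)$, and
$\sigma\in[\theta^2r^2/2,2r^2]$. Therefore
$G_{y,\sigma}\le C_\theta r^2\omega_{x_0,r}$ and
$\chi_{x,\sqrt t}\le C_\theta\,\omega_{x_0,r}$, which implies
\[
\Theta_{y,\sigma}(v-U)+|[v-U]_{x,\sqrt t}|^2\le C_\theta Kr^2 .
\]
Consequently, if $r_2\le r_1$ is small in terms of $K$, every point of
$\pa\mathcal C$ satisfies \eqref{eq:small} and
$|[v]_{x,\sqrt t}-\overline U(t,x)|\le\eta$.

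Suppose that the event of Proposition~\ref{pro:reg} occurs and that $\zeta>r^2$.
Then $|u-\overline U|\le2\eta$ on $\pa\mathcal C$. The maps
$\Pi((1-s)\overline U+su)$, $0\le s\le1$, form a homotopy from $\overline U$ to
$u|_{\pa\mathcal C}$. The latter is null-homotopic, because $u$ is continuous on
$\mathcal C$. This contradiction shows that $\zeta\le r^2$ on that event.
\end{proof}

From now on $\rho$ is fixed, and $C$ may depend on it. In the next lemma it is
essential that $K'$ does not depend on $r$.

\begin{lemma}\label{lem:reach}
For every $K$ there is $K'$ with the following property. For every small $r$
there are $\delta\in(0,r^2]$ and $c_r>0$ such that, whenever $\cE(v)\le K$, there
is $x_0\in M$ for which the event
\[
\mathcal A=\{\zeta\le\delta\}\cup
\big\{\zeta>\delta,\ \cE(u(\delta))\le K',\ \|u(\delta)-U_{x_0,r}\|_{x_0,r}^2\le K'r^2\big\}
\]
satisfies $\mP_v(\mathcal A)\ge c_r$.
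\end{lemma}

\begin{proof}
\emph{Step 1: choice of $x_0$.} We have
\[
\omega_{x_0,r}(x)\le Cr^{-n}\sum_{l\ge0}4^{-nl}\,\mathbf 1_{\{d(x,x_0)<2^lr\}} .
\]
Lemma~\ref{lem:poin} and the symmetry of $\Gamma$ then give
\[
\int\|v-v(x_0)\|_{x_0,r}^2\,dx_0\le Cr^2\cE(v)\Big(1+\sum_{l\ge0}2^{(2-n)l}\Big)\le CKr^2 .
\]
We can therefore fix $x_0$ with $\|v-v(x_0)\|_{x_0,r}^2\le CKr^2$. We write
$\omega=\omega_{x_0,r}$.

\emph{Step 2: the control.} We define a path of maps $U_s$, $0\le s\le1$. For
$s\le1/2$, the map $U_s$ is constant, and its value runs at constant speed along
a minimising geodesic from $v(x_0)$ to $p_*$. For $s\ge1/2$, let
$U_s=F_{4s-3}\circ\iota^{-1}$, extended by $p_*$. Thus $U_1=U_{x_0,r}$.

Since $X$ is surjective, it has a smooth right inverse $X^+$. Put
$V_s=X^+(U_s)\pa_sU_s$, so that $X(U_s)V_s=\pa_sU_s$. The gradient of $V_s$
vanishes outside $B(x_0,3r)$, and
\begin{equation}\label{eq:V}
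|V_s|+r|\nabla V_s|+r|\nabla U_s|\le C,\qquad\|U_s\|_{C^2}+\|V_s\|_{C^2}\le Cr^{-2}.
\end{equation}
Bounded sets of $C^2$ are precompact in $C^1$. By (W2), there is thus a finite
set $\mathcal H\subset\operatorname{span}\{\varphi_i\}\otimes\R^\nu$, depending
on $r$ but not on $v$, and a measurable choice $s\mapsto h_s\in\mathcal H$ with
\begin{equation}\label{eq:h}
\|h_s-V_s\|_{C^1}\le r .
\end{equation}
Write $h_s=\sum_i\varphi_i\,\gamma_i(s)$. Then $\sum_i|\gamma_i(s)|^2\le\Lambda_r$,
with $\Lambda_r$ depending only on $\mathcal H$.

Let $\delta\in(0,1]$. By Girsanov's theorem, there is a measure $\widetilde\mP$
under which the processes
\[
\beta_i(t)-\delta^{-1}\int_0^{t\wedge\delta}\gamma_i(t'/\delta)\,dt'
\]
are independent Brownian motions. Its density has second moment at most
$e^{\Lambda_r/\delta}$. The Cauchy--Schwarz inequality gives
\begin{equation}\label{eq:girs}
\mP_v(\mathcal A)\ge e^{-\Lambda_r/\delta}\,\widetilde\mP(\mathcal A)^2 .
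\end{equation}
Under $\widetilde\mP$, equation \eqref{eq:ito} holds for $t<\delta\wedge\zeta$
with the new Brownian motions and the additional drift
$\delta^{-1}X(u)h_{t/\delta}$.

\emph{Step 3: tracking the path.} We omit the index $s=t/\delta$ on $U$, $V$ and
$h$. Let $w=u-U$ and $Y=\|w\|_{x_0,r}^2$. The drift of $w$ is
$\tau(u)+\frac12qH(u)+\delta^{-1}\mathcal R$, where
\[
\mathcal R=\big(X(u)-X(U)\big)h+X(U)(h-V).
\]
By \eqref{eq:V} and \eqref{eq:h},
\[
|\mathcal R|+r|\nabla\mathcal R|\le C(|w|+r|\nabla w|+r).
\]
Hence $\mathcal R$ contributes at most $C\delta^{-1}(Y+r^2)$ to the drift of $Y$,
with $C$ independent of $r$.

Write $\tau=\tau(u)$. Since $\Delta u\cdot\tau=|\tau|^2$, the tension contributes
\[
2\int\omega\,w\cdot\tau-2r^2\int\omega|\tau|^2
+2r^2\int\big(\omega\Delta U-\nabla_{\nabla\omega}w\big)\cdot\tau .
\]
By Young's inequality this is at most $C_r(1+Y)$, for some $C_r\ge1$ depending on
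$r$ but not on $\delta$ or $v$. The term $\frac12qH(u)$ and the quadratic
variation are bounded in the same way, because they involve only $w$, $\nabla w$
and $\nabla u=\nabla w+\nabla U$. We now fix $\delta=r^2/C_r$, with $C_r$ the
constant for the sum of these terms, and obtain
\[
dY\le C\delta^{-1}(Y+r^2)\,dt+d\cM .
\]
Lemma~\ref{lem:mart} and Step 1 give
\begin{equation}\label{eq:Y}
\widetilde\mE\big[Y(\delta);\ \delta<\zeta\big]\le C(1+K)r^2 .
\end{equation}

In \eqref{eq:energy}, the control adds the drift
\[
2\delta^{-1}\int\nabla u\cdot\nabla(X(u)h)\le C\delta^{-1}\Big(\cE(u)+\int|\nabla h|^2\Big).
\]
By \eqref{eq:V} and \eqref{eq:h}, $\int|\nabla h|^2\le C(r^{n-2}+r^2)\le C$. A
second application of Lemma~\ref{lem:mart} gives
\begin{equation}\label{eq:E}
\widetilde\mE\big[\cE(u(\delta));\ \delta<\zeta\big]\le C(1+K).
\end{equation}
The constants in \eqref{eq:Y} and \eqref{eq:E} are independent of $r$. With
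$K'=4C(1+K)$, Markov's inequality yields $\widetilde\mP(\mathcal A)\ge1/2$. The
lemma now follows from \eqref{eq:girs}.
\end{proof}

These two lemmas lead to our main theorems.

\begin{theorem}\label{thm:pos}
Let $n\ge3$, and assume \textup{(W1)}, \textup{(W2)} and \textup{(T)}.
\begin{enumerate}
\item For all $K,T>0$ there is $c(K,T)>0$ such that
\[
\mP_v(\zeta\le T)\ge c(K,T)\qquad\text{for every }v\in C^\infty(M;N)
\text{ with }\cE(v)\le K .
\]
\item For every $v\in C^\infty(M;N)$ and every $K$,
\[
\mE_v\int_0^\zeta\mathbf 1_{\{\cE(u(t))\le K\}}\,dt\le\frac1{c(K,1)} .
\]
In particular, \eqref{eq:main} has no global stationary smooth solution.
\item For every $v\in C^\infty(M;N)$, almost surely either $\zeta<\infty$ or
$\cE(u(t))\to\infty$ as $t\to\infty$.
\end{enumerate}
\end{theorem}

\begin{proof}
Given $K$, take $K'$ from Lemma~\ref{lem:reach}. Then choose $r$ so small that
$2r^2\le T$ and Lemma~\ref{lem:collapse} applies with $K'$ in place of $K$. The
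Markov property at time $\delta$ gives
\[
\mP_v(\zeta\le T)\ge\mP_v(\zeta\le\delta+r^2)\ge\tfrac12\mP_v(\mathcal A)\ge c_r/2 .
\]
This proves (1).

By (1) and the Markov property, for each $t\ge0$,
\begin{equation}\label{eq:kill}
\mP_v(t<\zeta\le t+1\mid\mathcal F_t)\ge c(K,1)\,\mathbf 1_{\{t<\zeta,\ \cE(u(t))\le K\}} .
\end{equation}
We take expectations and integrate over $t\ge0$. The left-hand side gives at most
$1$, which proves the bound in (2). For a global stationary solution, the
probability that $\cE(u(t))\le K$ would be independent of $t$ and positive for
large $K$. This contradicts that bound.

Finally, $\mP_v(\zeta<\infty\mid\mathcal F_t)\to\mathbf 1_{\{\zeta<\infty\}}$
almost surely as $t\to\infty$. On $\{\zeta=\infty\}$, therefore, \eqref{eq:kill}
forces $\cE(u(t))>K$ for all large rational $t$. Since $K$ is arbitrary and the
energy is continuous in time, (3) follows.
\end{proof}

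\begin{theorem}\label{thm:as}
In addition to the hypotheses of Theorem~\ref{thm:pos}, assume that $X=P$ and
that $N$ is superstrongly unstable. Then there are $C,c>0$ such that
\[
\mP_v(\zeta>t)\le C\big(1+\cE(v)\big)e^{-ct}\qquad
\text{for all }v\in C^\infty(M;N)\text{ and }t\ge0 .
\]
In particular, every smooth solution blows up in finite time almost surely.
\end{theorem}

\begin{proof}
The function $q$ is continuous, and by (W2) it has no zero. Since $Q$ is negative
definite and $N$ is compact, \eqref{eq:J} and \eqref{eq:energy} give constants
$\gamma,b>0$ such that
\[
d\cE(u)\le(-\gamma\cE(u)+b)\,dt+d\cM .
\]
For integers $l\ge0$, put $p_l=\mP_v(\zeta>l)$ and
$a_l=\mE_v[\cE(u(l));\,l<\zeta]$. Lemma~\ref{lem:mart} and the Markov property
yield
\[
a_{l+1}\le e^{-\gamma}a_l+bp_l .
\]
Choose $K$ with $e^{-\gamma}+2b/K<1$, and let $\kappa=c(K,1)$. By
\eqref{eq:kill} and Markov's inequality,
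\[
p_{l+1}\le p_l-\kappa\,(p_l-a_l/K).
\]
Hence the quantity $S_l=p_l+\frac\kappa{2b}a_l$ satisfies
\[
S_{l+1}\le\Big(1-\frac\kappa2\Big)p_l+\Big(e^{-\gamma}+\frac{2b}K\Big)\frac\kappa{2b}\,a_l .
\]
Both brackets are smaller than $1$, so $S_l$ decays geometrically. Since
$p_l\le S_l$ and $S_0\le C(1+\cE(v))$, the theorem follows.
\end{proof}

\begin{remark}
The singularity is a loss of continuity: on $\{\zeta<\infty\}$, the map $u$ is
not uniformly continuous on $[0,\zeta)\times M$. Otherwise $m$ would be uniformly
continuous too. Lemma~\ref{lem:pick}, applied with a fixed small $R$, would then
bound $\nabla m$ and hence $\nabla u$ up to time $\zeta$, contrary to
Definition~\ref{def:sol}.
\end{remark}

\section{Examples}\label{sec:ex}

In this section $M$ is any closed connected manifold of dimension $n\ge3$, and
the noise satisfies (W1) and (W2).

\begin{corollary}
For the equation
\[
du=(\Delta u+|\nabla u|^2u)\,dt+u\times\circ\,dW,\qquad u(t):M\to\mS^2,
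\]
all the conclusions of Theorem~\ref{thm:pos} hold.
\end{corollary}

\begin{proof}
The map $e\mapsto y\times e$ is onto $T_y\mS^2$, and $\pi_3(\mS^2)=\Z$.
\end{proof}

\begin{corollary}
Let $X=P$. Let $N$ be either the unit sphere $\mS^k\subset\R^{k+1}$ with
$3\le k\le n$, or the group $SU(\ell)\subset\mathbb C^{\ell\times\ell}$ with
$\ell\ge2$. Then $\mP_v(\zeta<\infty)=1$ for every smooth $v$, with the tail
bound of Theorem~\ref{thm:as}.
\end{corollary}

\begin{proof}
Condition (T) holds because $\pi_k(\mS^k)=\Z$ and $\pi_3(SU(\ell))=\Z$. On the
sphere, $A(z,z')=-(z\cdot z')y$, and \eqref{eq:Q} gives $Q(z)=(2-k)|z|^2$.

In general, the Gauss equation gives $Q(z)=A(z,z)\cdot H-2\Ric(z,z)$, where
$H=\tr A$. For $SU(\ell)$ with the Hilbert--Schmidt metric,
\[
H(y)=-(\ell-\ell^{-1})y,\qquad A(z,z)\cdot y=-|z|^2,\qquad\Ric(z,z)=\tfrac\ell2|z|^2 .
\]
Hence $Q(z)=-|z|^2/\ell$.
\end{proof}

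For $\mS^2$ the form $Q$ vanishes, and we do not know whether the second
alternative in Theorem~\ref{thm:pos}(3) can occur. Our argument also says nothing
about $n=2$, where the scaled energy of a thin tube is not small.

\section{Appendix}

\begin{lemma}\label{lem:mart}
Let $\cM$ be a continuous local martingale on $[0,\zeta)$ with $\cM_0=0$.
\begin{enumerate}
\item For $\lambda,a>0$, the probability that
$\cM_t-\frac\lambda2\langle\cM\rangle_t>a$ for some $t<\zeta$ is at most
$e^{-\lambda a}$.
\item Let $Y\ge0$ be a continuous semimartingale on $[0,\zeta)$ with
deterministic $Y_0$. Suppose that $dY\le(aY+b)\,dt+d\cM$, where $a\in\R$ and
$b\ge0$. Then
\[
\mE[Y_t;\ t<\zeta]\le e^{at}Y_0+b\int_0^te^{as}ds .
\]
If $a\ge0$, the probability that $Y_s>\lambda$ for some $s<t\wedge\zeta$ is at
most $e^{at}(Y_0+bt)/\lambda$.
\end{enumerate}
\end{lemma}

\begin{proof}
The processes $\exp(\lambda\cM_t-\frac{\lambda^2}2\langle\cM\rangle_t)$ and
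$e^{-at}Y_t-b\int_0^te^{-as}ds$ are local supermartingales on $[0,\zeta)$, and
they are bounded below on bounded time intervals. All the assertions follow from
optional stopping and Fatou's lemma.
\end{proof}

The next lemma uses Schoen's point-picking argument \cite{Sch}.

\begin{lemma}\label{lem:pick}
For $C_0>0$ and $\eta\in(0,1)$ there is $\eps_0>0$ with the following property.
Let $R\le\eps_0$, and let $m:[t_1-R^2,t_1]\times M\to N$ be of class $C^{1,2}$
with $|\pa_tm-\Delta m|\le C_0(1+|\nabla m|^2)$. Suppose that for all
$t\in[t_1-R^2,t_1]$, $x\in\overline B(x_1,R)$ and $0<s\le R$,
\[
\min\Big\{s^{2-n}\int_{B(x,s)}|\nabla m(t)|^2,\ \osc_{B(x,s)}m(t)\Big\}\le\eps_0 .
\]
Then $R|\nabla m(t_1,x_1)|\le\eta$.
\end{lemma}

\begin{proof}
Let $\varrho(t,x)=\max\{d(x,x_1),\sqrt{t_1-t}\}$, and let $(t_2,x_2)$ maximise
$(R-\varrho)|\nabla m|$ on $\{\varrho\le R\}$. Suppose that the maximum exceeds
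$\eta$. Put $\lambda=|\nabla m(t_2,x_2)|$ and $s=\eta/2\lambda$. Then
$s<(R-\varrho(t_2,x_2))/2$, and so $|\nabla m|\le2\lambda$ on
$[t_2-s^2,t_2]\times B(x_2,s)$.

Define $\tilde m(t,\xi)=m(t_2+s^2t,\exp_{x_2}(s\xi))$ for $t\in[-1,0]$ and
$|\xi|<1$. The rescaled metrics are uniformly elliptic and uniformly smooth. With
respect to them,
\[
|\nabla\tilde m|\le\eta,\qquad|\nabla\tilde m(0,0)|=\eta/2,\qquad
|\pa_t\tilde m-\Delta\tilde m|\le2C_0 .
\]
The interior $W^{2,1}_p$ estimate and the parabolic Sobolev embedding, for large
$p$ \cite[Chapters II and IV]{LSU}, bound $\nabla\tilde m(0,\cdot)$ in
$C^{1/2}(B_{1/2})$ by a constant depending on $C_0$, $M$ and $N$. Hence
$|\nabla\tilde m(0,\xi)-\nabla\tilde m(0,0)|\le\eta/(4\sqrt n)$ for
$|\xi|\le c\eta^2$. It follows that
\[
s^{2-n}\int_{B(x_2,s)}|\nabla m(t_2)|^2\ge c\eta^{2n+2},\qquad
\osc_{B(x_2,s)}m(t_2)\ge c\eta^3 .
\]
For small $\eps_0$ this contradicts the hypothesis.
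\end{proof}

\begin{lemma}\label{lem:poin}
For all $s>0$ and $v\in C^1(M;\R^L)$,
\[
\iint_{d(x,y)<s}|v(x)-v(y)|^2\,dx\,dy\le Cs^{n+2}\int|\nabla v|^2 .
\]
\end{lemma}

\begin{proof}
For small $s$, choose a maximal $s$-separated set in $M$. The balls $B$ of radius
$2s$ about its points have bounded overlap, and every pair $x,y$ with $d(x,y)<s$
lies in one of them. Poincar\'e's inequality gives
\[
\iint_{B\times B}|v(x)-v(y)|^2\le Cs^{n+2}\int_B|\nabla v|^2,
\]
and we sum over the balls. For $s$ bounded below, we use Poincar\'e's inequality
on $M$.
\end{proof}

\end{document}
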